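\documentclass[a4paper,11pt,leqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{construction}[equation]{Construction}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\title{The Homeomorphism Group Problem in Odd Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

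\begin{document}
\maketitle

\begin{abstract}
We prove that the homeomorphism group of a manifold of odd dimension at least five is never an absolute neighborhood retract. This answers the homeomorphism group problem in the negative. The proof produces a compact set of homeomorphisms of a handlebody which carries nonzero rational homology classes of the homeomorphism group in infinitely many degrees. In particular, this group is locally contractible as a space, while its $\infty$-topos of sheaves is not locally contractible.
\end{abstract}

\section{Introduction}

Absolute neighborhood retracts (ANRs), which go back to Borsuk, are the metrizable spaces on which homotopy theory can be done with arbitrarily fine control. They are the classical setting for cell-like maps \cite{Lac} and approximate fibrations \cite{CD}. They play the same role in the topos-theoretic treatment of these notions by Lurie \cite{Lur} and by Kremer and Volpe \cite{KV}. The $\infty$-topos of sheaves on an ANR is locally contractible and has the expected shape, and this is what connects the abstract theory with geometric topology.

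To apply such methods to families of manifolds, one wants to know whether the basic parameter space, the group $\Homeo(M)$ of a compact manifold with the compact-open topology, is an ANR. This is the \emph{homeomorphism group problem}, which dates from around 1970; see \cite{Wes}. By results of Geoghegan \cite{Geo} and Toru\'nczyk \cite{Tor1}, it is equivalent to asking whether $\Homeo(M)$ is a Hilbert manifold. The group is always locally contractible, by \v{C}ernavski\u{\i} \cite{Cer} and Edwards--Kirby \cite{EK}. It is an ANR for surfaces, by Luke--Mason \cite{LM}, and for Hilbert cube manifolds, by Ferry \cite{Fer} and Toru\'nczyk \cite{Tor2}. The group of PL homeomorphisms of a compact PL manifold is also an ANR \cite{Hav}. In the other direction, Cauty \cite{Cau1} found a metric linear space which is not an ANR, so a positive answer cannot follow from local contractibility alone.

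Our main result is that the answer is negative.

\begin{theorem}\label{main}
Let $M$ be a nonempty topological manifold of odd dimension $n\geq 5$. Then neither $\Homeo(M)$ nor its subgroup $\Homeo_\partial(M)$ of homeomorphisms fixing the boundary is an ANR.
\end{theorem}

For example, $\Homeo_\partial(D^5)$ is contractible and locally contractible, but it is not an absolute retract and is not homeomorphic to Hilbert space. The obstruction is the one in Borsuk's locally contractible compactum which is not an ANR \cite{Bor}: a compact subset of an ANR carries only a finite-dimensional part of its homology.

\begin{theorem}\label{compact}
Let $n=2p+1\geq5$, and let $V$ be the boundary connected sum of two copies of $S^p\times D^{p+1}$. There is a compact subset $Z\subset\Homeo_\partial(V)$ such that the map on singular homology
\[ H_i(Z;\Q)\longrightarrow H_i(\Homeo_\partial(V);\Q) \]
is nonzero for every $i=k(n-3)-1$ with $k\geq2$.
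\end{theorem}

This also rules out the weaker hypotheses under which the theory of \cite{KV} is developed.

\begin{corollary}\label{shape}
The space $\Homeo_\partial(V)$ is not homotopy dominated by a CW complex. Its $\infty$-topos of sheaves is not of constant shape, and hence is not locally contractible.
\end{corollary}

The classes in Theorem \ref{compact} come from Watanabe's graph surgery \cite{Wat}, a parametrized form of the clasper calculus of Goussarov and Habiro \cite{Gou,Hab}. Following Budney--Gabai \cite{BG}, we picture $V$ as a barbell. In Section \ref{sec:graphs} we show that the classes arise from a single class by repeatedly twisting the bar, and that such twists can be moved through a trivalent vertex. This is a geometric counterpart of a familiar consequence of the IHX relation for diagrams \cite{Vog}.

The main new step is in Section \ref{sec:compact}. There we rebuild cycles for all these classes at once, using one compact set of data together with cycles for the same classes placed in arbitrarily small copies of $V$. We iterate this alternately for the homeomorphisms and for their inverses, in the spirit of the shrinking arguments of Bing \cite{Bin} and Freedman \cite{Fre}. The resulting cycles are equicontinuous in both directions.

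The twists we use exist only in odd dimensions, and we do not decide the problem in even dimensions.

\begin{remark}
Theorem \ref{compact} conflicts with one statement in the literature. It is asserted in \cite{Cau2} that every locally equiconnected metrizable space, and so every locally contractible metrizable group, is an \emph{algebraic ANR}. A compact subset of an algebraic ANR carries only a finite-dimensional part of its rational homology, so that assertion cannot hold as stated. We use nothing from \cite{Cau2}. We have not located the step of its proof that fails, and we make no claim about the fixed point theorems deduced there.
\end{remark}

\section{Recollections on embeddings and homeomorphisms}

This section fixes notation and states the general results used in Section \ref{sec:graphs}. Throughout,
\[ n=2p+1\geq5,\qquad u=p-1,\qquad D=D^{n-1}, \]
so that $2u=n-3$. We suppress the rounding of corners.

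\subsection{Chains of homeomorphisms}

Homology has rational coefficients, and $C_*$ denotes normalized singular chains. Products of chains are formed with the shuffle map, which is associative and graded symmetric. We use the same symbol for a homotopy class and its Hurewicz image. Recall that the Hurewicz map of a topological group or loop space is rationally injective in positive degrees.

An embedding $\phi\colon X\to Y$ of compact $n$-manifolds induces a homomorphism
\[ \phi_*\colon\Homeo_\partial(X)\to\Homeo_\partial(Y), \]
where $\phi_*h$ is $\phi h\phi^{-1}$ extended by the identity. This is jointly continuous in $\phi$ and $h$, so chains of embeddings act on chains of homeomorphisms. We write this action by juxtaposition, and the Pontryagin product with a dot. The same applies to the groups $\Diff_\partial(X)$ of diffeomorphisms which are the identity near the boundary.

\subsection{Spaces of embeddings}

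The following is a special case of the disjunction theorem of Goodwillie and Klein \cite[Theorem E]{GK}.

\begin{theorem}\label{GK}
Let $Q_1,\dots,Q_r$ be disjoint neatly embedded $p$-discs in $D^n$. Let $P$ be obtained by attaching $p$-handles to a collar on a submanifold $\partial_0P\subset\partial D^n$ which misses the $Q_i$. Then the map of cubes
\[ \Emb\Big(P,D^n\setminus\bigcup_{i\in S}Q_i\Big)\longrightarrow\Map\Big(P,D^n\setminus\bigcup_{i\in S}Q_i\Big),\qquad S\subset\{1,\dots,r\}, \]
of smooth embeddings and of maps fixing $\partial_0P$ induces an $ru$-connected map on total homotopy fibers.
\end{theorem}

Here $ru$ is the value of $n-2p-1+r(n-p-2)$ in our dimensions. A \emph{framed arc} in an $n$-manifold is a smooth embedding of $[0,1]\times D$ which is prescribed near its ends.

\begin{proposition}\label{arcs}
\begin{enumerate}[(1)]
\item The derivative map from the space of framed arcs in $X$ to the loop space of the frame bundle of $X$ is $(n-3)$-connected.
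\item The space $\Emb_\partial(D^1,D^n)$ of long knots is $(2n-7)$-connected.
\end{enumerate}
\end{proposition}

Part (1) is general position together with Smale--Hirsch theory. For (2), see \cite{Bud}.

\subsection{Smoothing theory}

\begin{theorem}[\cite{BL,KS}]\label{smoothing}
Let $X$ be a compact framed smooth manifold of dimension $n\geq5$. Then the homotopy quotient $\Homeo_\partial(X)/\Diff_\partial(X)$ is weakly equivalent to a union of components of
\[ \Map_*(X/\partial X,\mathrm{Top}(n)/O(n)). \]
For a framing-preserving embedding $X\to\operatorname{int}Y$ of codimension zero, extension by the identity corresponds to precomposition with the collapse $Y/\partial Y\to X/\partial X$.
\end{theorem}

\section{Twists and graph surgery}\label{sec:graphs}

In this section we construct the homology classes of Theorem \ref{compact} and prove the relations among them. All embeddings are smooth.

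\subsection{Handlebodies}

Let $N$ be $S^p\times D^{p+1}$ with a tube $[0,1]\times D$ attached to its boundary along $\{1\}\times D$. We call this tube the \emph{stem}, and $\{0\}\times D$ the \emph{root}. Let $V_r$ consist of a stem and $r$ copies of $N$, its \emph{handles}, whose roots are attached to disjoint little discs in $\{1\}\times D$. Thus $V_0$ is a ball, $V_1\cong N$, and $V_r\simeq\bigvee_rS^p$ is the exterior of $r$ standard $p$-discs in $D^n$.

An embedding is \emph{rooted} if it is the identity near the root. For a compact family we require this on a common neighborhood. Let $\E_r$ be the space of rooted embeddings $N\to V_r$. Its base point is the standard unknotted embedding $o$ of $N$ into the stem.

A rooted embedding $V_s\to V_t$ can be applied to any $s$ handles of $V_{r+s}$. We group these handles into a copy of $V_s$ and extend by the identity, obtaining an embedding $V_{r+s}\to V_{r+t}$. The regrouping is canonical up to isotopy, and operations on disjoint sets of handles commute. We label handles by variables and use three instances of this.
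\begin{itemize}
\item \emph{Substitution.} If $\alpha$ is a homology class of $\E_r$ or of $\Diff_\partial(V_r)$, and $f\in H_*(\E_s)$, then $\alpha(\dots,f,\dots)$ is the result of applying $f$ to the indicated handle. In particular, $\alpha(f)=\pm f\circ\alpha$ for $\alpha\in H_*(\E_1)$.
\item \emph{Deleting} a handle means applying $o\colon N\to V_0$ to it.
\item \emph{Closing} two handles means applying the embedding $\cl\colon V_2\to V_0$ which places them as a \emph{Hopf pair}: each is standardly embedded, and their core spheres form a Hopf link. In formulas, $\cl$ closes the handles labelled $c$ and $c'$.
\end{itemize}
A class is \emph{Brunnian} if it vanishes after deleting any one handle.

\begin{lemma}\label{brunnian}
For $r=2,3$, the forgetful map $\pi_{(r-1)u}\E_r\to\pi_{(r-1)u}\Omega^pV_r$ is an isomorphism on Brunnian subgroups.
\end{lemma}

\begin{proof}
The deletion maps form the cubes of Theorem \ref{GK}, with $P=N$ and $\partial_0P$ the root. They have compatible sections up to homotopy, given by the inclusions $V_{r-1}\subset V_r$. Hence the homotopy groups of the total fibers are the Brunnian subgroups. Finally, $(r-1)u<ru$.
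\end{proof}

By Hilton's theorem, the Brunnian subgroup of $\pi_u\E_2$ is therefore infinite cyclic. Its generator $[x,y]$ maps to the Whitehead product of the two handles, and $[y,x]=\pm[x,y]$.

The closed complement of $o(N)$ in $V_s$ is a copy of $V_{s+1}$, whose new handle is a meridian of $o(N)$. Isotopy extension gives a fiber sequence
\[ \Diff_\partial(V_{s+1})\to\Diff_\partial(V_s)\to\E_s. \]
The first map deletes the new handle, so it has a homotopy section. Thus the connecting map $\partial\colon\pi_d\E_s\to\pi_{d-1}\Diff_\partial(V_{s+1})$ is an isomorphism onto the kernel of this deletion. Since $\partial$ commutes with deleting the other handles, it is an isomorphism on Brunnian subgroups. In particular, the Brunnian subgroup of $\pi_{u-1}\Diff_\partial(V_3)$ is infinite cyclic, generated by
\[ \eta=\partial[x,y]. \]
Consequently, permuting or reflecting the handles of $V_3$, or twisting their stems, changes $\eta$ at most by a sign.

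\subsection{Twists}

Let $\Gamma$ be the group of smooth paths $\gamma\colon[0,1]\to SO(n-1)$ which equal $1$ near the ends. It acts on any tube $[0,1]\times D$ by the \emph{twists} $(t,z)\mapsto(t,\gamma(t)z)$. Since $\Gamma\simeq\Omega SO(n-1)$, its homology is concentrated in even degrees. By Proposition \ref{arcs}(2), the inclusion of $\Gamma$ into the space of framed arcs running through the tube is an isomorphism on $H_{2u}$.

A \emph{U-turn} through a handle is a framed arc in it which enters and leaves through two fixed little discs in the root. By Proposition \ref{arcs}(1), the group $\pi_u$ of the space of U-turns is $\pi_pN\oplus\pi_pSO(n)$. Up to sign, it has a unique element $\lambda$ which maps to a generator of $\pi_pN$ and vanishes when the handle is deleted.

\begin{construction}\label{ad}
Isotope the inclusion $N\to V_2$ of the handle $y$ so that its stem makes a U-turn through $x$ before reaching $y$. Varying this U-turn by $\lambda$ gives a class
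\[ \ad(x,y)\in H_u(\E_2). \]
It vanishes after deleting $x$, by the choice of $\lambda$. It vanishes after deleting $y$, because the space of rooted embeddings of a ball is contractible. In $\Omega^pV_2$, this family is the holonomy of the generating family of loops in $x$ acting on $y$. It therefore represents the Whitehead product of $x$ and $y$, up to sign.
\end{construction}

\begin{construction}\label{kappa}
Place a Hopf pair in a tube. Isotope the standard framed arc so that it makes one U-turn through each member of the pair, and vary the two U-turns independently by $\lambda$. This family over $S^u\times S^u$ determines a class
\[ \kappa\in H_{2u}(\Gamma). \]
By the uniqueness of $\lambda$ and the symmetry of the Hopf link, reversing the tube, reversing a U-turn, or exchanging the two members of the pair changes $\kappa$ at most by a sign.
\end{construction}

Letting $\Gamma$ act on the stem of $N$, we regard $\kappa$ also as a class in $H_{2u}(\E_1)$. By construction,
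\[ \kappa(y)=\pm\cl\ad(c,\ad(c',y)). \]
This class commutes with all of $H_*(\E_1)$, since twists can be slid into a small neighborhood of the root. We write $\kappa_x$ for $\kappa$ applied to the handle $x$. Sliding twists along the stem also gives
\begin{equation}\label{slide}
\kappa_y\circ\ad(x,y)=\ad(x,y)\circ\kappa.
\end{equation}

\begin{lemma}\label{ihx}
In $H_{2u}(\E_3)$ we have $[z,\ad(x,y)]=\pm[z,[x,y]]$.
\end{lemma}

\begin{proof}
Both classes are represented by maps $S^u\times S^u\to\E_3$ which equal $o$ whenever the parameter of the outer bracket is at its base point. These maps factor through $S^u\wedge S^u_+\simeq S^u\vee S^{2u}$, so both classes are Hurewicz images of elements of $\pi_{2u}\E_3$. Both are Brunnian in homology. Up to sign, both map to the iterated Whitehead product of $z$, $x$ and $y$ in $H_{2u}(\Omega^pV_3)$.

For a suitable sign, their difference is thus the Hurewicz image of some $\zeta\in\pi_{2u}\E_3$, and it vanishes in $H_{2u}(\Omega^pV_3)$. Let $\epsilon_x,\epsilon_y,\epsilon_z$ be the commuting idempotents which delete a handle and then include $V_2$ in $V_3$. Replacing $\zeta$ by $(1-\epsilon_x)(1-\epsilon_y)(1-\epsilon_z)\zeta$ makes it Brunnian without changing its Hurewicz image. Its image in $\pi_{2u}\Omega^pV_3$ is torsion, so $\zeta$ is torsion by Lemma \ref{brunnian}.
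\end{proof}

We now define
\[ L(y)=\cl[c,[c',y]]\in H_{2u}(\E_1),\qquad A(x,y)=\ad(x,y)\circ L\in H_{3u}(\E_2). \]

\begin{proposition}\label{relations}
The following relations hold.
\begin{enumerate}[(1)]
\item $A(x,y)=\pm A(y,x)$;
\item $\kappa_x\circ A(x,y)=A(x,y)\circ\kappa$;
\item $L\circ L=\pm\kappa\circ L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Applying Lemma \ref{ihx} to the inner bracket of $L$ gives
\begin{equation}\label{linear}
L(\ad(x,y))=\pm L([x,y]).
\end{equation}
The right-hand side is symmetric up to sign, which proves (1). By \eqref{slide}, and since $\kappa$ commutes with $L$, we have $\kappa_x\circ A(y,x)=A(y,x)\circ\kappa$. Using (1) on both sides gives (2), with no sign. For (3), apply Lemma \ref{ihx} and then \eqref{linear}:
\begin{align*}
L(L(y))=\cl L([c,[c',y]])&=\pm\cl L([c,\ad(c',y)])\\
&=\pm\cl L(\ad(c,\ad(c',y)))=\pm L(\kappa(y)).\qedhere
\end{align*}
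\end{proof}

\subsection{Graph surgery}

We \emph{glue} a handle $y$ of $V_r$ to a handle of $V_{s+1}$ as follows. Embed $V_r$ in $V_{r-1+s}$ by applying $o\colon N\to V_s$ to $y$, and embed $V_{s+1}$ as the complement of $o(N)$ in $V_s$. Up to isotopy, the two handlebodies lie side by side and the two chosen handles form a Hopf pair, so the construction is symmetric.

Let $\alpha\in\pi_{d-1}\Diff_\partial(V_r)$ and $\alpha'\in\pi_{d'-1}\Diff_\partial(V_{s+1})$ be Brunnian, and put $\mathcal G=\Diff_\partial(V_{r-1+s})$. Representatives give based maps $a\colon\partial D^d\to\mathcal G$ and $a'\colon\partial D^{d'}\to\mathcal G$ with commuting images, and hence a map
\begin{equation}\label{product}
S^d\times S^{d'}\to B\mathcal G.
\end{equation}
Each of the two embeddings deletes a handle. So $a$ and $a'$ extend to maps $e\colon D^d\to\mathcal G$ and $e'\colon D^{d'}\to\mathcal G$.

\begin{lemma}\label{gluing}
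\begin{enumerate}[(1)]
\item Up to homotopy, \eqref{product} factors through the collapse to $S^{d+d'}$, by a unique class $\alpha*\alpha'\in\pi_{d+d'-1}\mathcal G$. This class is Brunnian.
\item Up to sign, $\alpha*\alpha'$ is represented by the map $F\colon\partial(D^d\times D^{d'})\to\mathcal G$ given by
\[ F(t,t')=\begin{cases}e'(t')a(t)&\text{if }t\in\partial D^d,\\ e(t)a'(t')&\text{if }t'\in\partial D^{d'}.\end{cases} \]
\item If $d\geq2$ and $\alpha'=\partial f$ with $f\in\pi_{d'}\E_s$, then $\alpha*\alpha'=\pm\alpha(\dots,f)$ in homology.
\end{enumerate}
\end{lemma}

\begin{proof}
The principal bundle classified by \eqref{product} is obtained from $D^d\times D^{d'}\times\mathcal G$ by gluing with $a(t)$ over $t\in\partial D^d$ and with $a'(t')$ over $t'\in\partial D^{d'}$. The maps $e$ and $e'$ trivialize it over $S^d\vee S^{d'}$, and the top cell is then attached by $F$. This proves (2) and the existence in (1). The top cell of any product of spheres splits off after one suspension. By the Puppe sequence, a based factorization through the collapse onto the top cell is therefore unique.

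If a handle coming from $V_r$ is deleted, then $a$ becomes null-homotopic through diffeomorphisms supported away from $V_{s+1}$. The map \eqref{product} then factors through $S^{d'}$, where it is null. The other handles are treated symmetrically, so $\alpha*\alpha'$ is Brunnian.

For (3), choose $e'$ by isotopy extension, supported in $V_s$ and with $e'(t')\circ o=f(t')$. Then $e'ae'^{-1}$ is a map on $S^{d-1}\times S^{d'}$ representing $\pm\alpha(\dots,f)$. The map $F$ is homotopic to $Fe'^{-1}e^{-1}$. The latter equals $1$ for $t'\in\partial D^{d'}$ and equals $(e'ae'^{-1})a^{-1}$ for $t\in\partial D^d$. The factor $a^{-1}$ does not change the image of the fundamental class of $S^{d-1}\times S^{d'}$. Indeed, the only additional term in the diagonal formula involves the restriction of $e'ae'^{-1}$ to $\{*\}\times S^{d'}$, which is constant.
\end{proof}

Let $\Theta$ be a connected graph with $v\geq1$ trivalent vertices and $r$ legs. Cut some edges to obtain a tree, glue copies of $V_3$ according to this tree, and close the pairs of handles belonging to the cut edges. This places $v$ copies of $V_3$ in $V_r$, with a Hopf pair for each inner edge. Up to isotopy and the symmetries of $V_3$ considered above, the configuration depends only on $\Theta$.

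Using $\eta$ on each copy gives a map $(S^u)^v\to B\Diff_\partial(V_r)$. By Lemma \ref{gluing} and induction, it factors through the top cell. The uniqueness of such factorizations shows that the resulting Brunnian class
\[ [\Theta]\in\pi_{vu-1}\Diff_\partial(V_r) \]
is well defined up to sign. Joining legs of two graphs corresponds to $*$, and joining two legs of one graph corresponds to $\cl$.

\begin{theorem}[Watanabe]\label{watanabe}
Suppose that $\Theta$ has no legs and has $2k\geq4$ vertices. If $\Theta$ is nonzero in the rational vector space of vertex-oriented trivalent graphs modulo the AS and IHX relations, then $[\Theta]$ has infinite order in $\pi_{2ku-1}\Diff_\partial(D^n)$.
\end{theorem}

This is \cite[Theorem 3.1]{Wat} with its corrigendum; see also \cite[Theorem 1.1 and Section 2]{BW}. It is shown there that the Kontsevich classes evaluate on the surgery bundle over $(S^u)^{2k}$ to a nonzero multiple of the class of $\Theta$. The bundle inserted at each vertex is the exterior of a Borromean family of string links. It is Brunnian, and hence a multiple of $\eta$. The vertical framings used in \cite{Wat} do not matter for $k\geq2$, since $\Omega^nSO(n)$ has no rational homotopy above degree $n-3$.

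\subsection{The barbell}

From now on we write
\[ V=N_-\cup([0,1]\times D)\cup N_+\cong V_2,\qquad G=\Homeo_\partial(V), \]
where $N_\pm$ are copies of $N$ attached by their roots to the two ends of the \emph{bar} $[0,1]\times D$. We write $L_\pm$ for $L$ applied to $N_\pm$, and we let $\Gamma$ act on the bar. Sliding twists shows that the action of $\kappa$ on the bar agrees in homology, up to sign, with its action on either stem.

A \emph{bubble} is the graph with two vertices joined by two edges and with one leg at each vertex. Let $\beta_k\in\pi_{2ku-1}\Diff_\partial(V)$ be the class of a chain of $k$ bubbles. By construction, $\beta_2*\beta_2=\pm\beta_4$.

\begin{proposition}\label{beta}
\begin{enumerate}[(1)]
\item For $k\geq1$, both $L_-\beta_k$ and $L_+\beta_k$ equal $\pm\beta_{k+1}$ in homology.
\item For $k\geq2$, we have $\kappa\beta_k=\pm\beta_{k+1}$ in homology.
\item For $k\geq2$, the class $\beta_k$ is nonzero in $H_{2ku-1}(G)$.
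\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{gluing}(3), attaching a vertex to a leg amounts to substituting a bracket. Attaching two vertices and closing an edge shows that attaching a bubble amounts to substituting $\cl[c,[c',y]]=L(y)$. This proves (1). Proposition \ref{relations}(3) then gives
\[ \kappa\beta_k=\pm\kappa L_+\beta_{k-1}=\pm L_+L_+\beta_{k-1}=\pm\beta_{k+1}, \]
which is (2).

For (3), let $j_0,j_1\colon V\to\operatorname{int}D^n$ be the embeddings which respectively delete and close the two handles. Then $j_0\beta_k=0$, whereas $j_1\beta_k$ is the class of a necklace of $k$ bubbles. The weight system of $\mathfrak{so}_3$ takes the value $\pm3\cdot2^k$ on this necklace. So $j_1\beta_k$ has infinite order by Theorem \ref{watanabe}.

The embeddings $j_0$ and $j_1$ are regularly homotopic, so they induce homotopic framings of $V$. Their collapse maps $S^n\to V/\partial V$ agree in homology. Since $V/\partial V$ is $p$-connected, their suspensions lie in the stable range and thus differ by a torsion element. By Theorem \ref{smoothing}, $j_0$ and $j_1$ induce the same map on $\pi_{2ku}(G/\Diff_\partial(V))\otimes\Q$. Hence $\beta_k$ is not in the image of this group. It follows that $\beta_k$ is nonzero in $\pi_{2ku-1}(G)\otimes\Q$, and therefore in homology.
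\end{proof}

\section{Compact sets of homeomorphisms}\label{sec:compact}

In this section we represent all the classes $\beta_k$, $k\geq2$, inside one compact subset of $G$. Embeddings are now topological and carry the compact-open topology. Fix a metric on $V$. Let $\ell\colon V\to[0,1]$ be the coordinate along the bar, extended by $0$ on $N_-$ and by $1$ on $N_+$.

\subsection{Towers and patterns}

Put $\beta=2\beta_2$. If $a_0\colon S^{4u-1}\to\Diff_\partial(V)$ represents $\beta_2$ and $\tau$ is a reflection fixing the base point, then $a(t)=a_0(t)a_0(\tau t)^{-1}$ represents $\beta$ and satisfies $a(\tau t)=a(t)^{-1}$. Let $b\in C_{4u-1}(G)$ be the image under $a$ of a fundamental cycle on which $\tau$ acts by $-1$. Inversion in $G$ then takes $b$ to $-b$. We also fix a cycle in $C_{2u}(\Gamma)$ representing $\kappa$, and denote it by the same letter.

\begin{definition}
A \emph{tower} in a subset $S\subset G$ consists of chains $b_k,q_k\in C_*(S)$, for $k\geq0$, such that $b_0=b$ and
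\begin{equation}\label{tower}
\partial q_k=\kappa b_k-b_{k+1}\quad\text{in }C_*(G).
\end{equation}
\end{definition}

In a tower, $b_k$ is a cycle representing $\kappa^k\beta=\pm2\beta_{k+2}\neq0$. The group $G$ contains the tower $b_k=\kappa^kb$, $q_k=0$. If $S$ contains a tower, then so does $S^{-1}$: apply inversion, which commutes with the action of $\Gamma$, and change the sign.

\begin{definition}
A \emph{pattern} is a compact set $K$ of tuples $(g;\phi_1,\dots,\phi_m)$, for a fixed $m$, where $g\in G$ and the $\phi_i\colon V\to V$ are embeddings with disjoint images. We require that $g=1$ in at least one tuple. For $S\subset G$, put
\[ K(S)=\{g\,\phi_{1*}(h_1)\cdots\phi_{m*}(h_m)\mid(g;\phi_1,\dots,\phi_m)\in K,\ h_i\in S\cup\{1\}\}. \]
The pattern is \emph{admissible} if $K(S)$ contains a tower whenever $S$ does. Its \emph{source mesh} is the largest diameter of a set $\phi_i(V)$, and its \emph{target mesh} is the largest diameter of a set $g\phi_i(V)$.
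\end{definition}

The \emph{composite} $K\circ K'$ consists of the tuples
\[ \Big(g\prod_i\phi_{i*}(g_i);\ (\phi_i\phi_{ij})_{i,j}\Big),\qquad(g;(\phi_i)_i)\in K,\quad(g_i;(\phi_{ij})_j)\in K'. \]
It satisfies $(K\circ K')(S)=K(K'(S))$. The \emph{mirror} $K^\vee$ consists of the tuples $(g^{-1};(g\phi_i)_i)$, and satisfies $K^\vee(S)=K(S^{-1})^{-1}$. Both operations therefore preserve admissibility. Taking the mirror exchanges the two meshes.

\begin{lemma}\label{normalize}
Let $K$ be a pattern, and let $b'$ be a cycle representing a nonzero multiple of $\kappa^j\beta$, where $j\geq1$. Suppose that whenever $S$ contains a tower, there are chains $b'_k,q'_k\in C_*(K(S))$ satisfying \eqref{tower} with $b'_0=b'$. Then $K$ is contained in an admissible pattern which involves the same embeddings.
\end{lemma}

\begin{proof}
After rescaling, there is a chain $q$ with $\partial q=\kappa^jb-b'$. The sequences
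\[ b,\ \kappa b,\ \dots,\ \kappa^{j-1}b,\ b'_0,\ b'_1,\ \dots\qquad\text{and}\qquad 0,\ \dots,\ 0,\ q,\ q'_0,\ q'_1,\ \dots \]
form a tower. The finitely many added chains lie in a compact set $C\subset G$ which does not depend on $S$. Choose one tuple of embeddings $(\phi_i)_i$ occurring in $K$, and add the tuples $(g;(\phi_i)_i)$ with $g\in C$.
\end{proof}

\subsection{Subdivision}

We first replace the barbell by a chain of short barbells. Twists can be passed from one barbell to the next, and this allows a fixed finite set of chains to serve in all degrees.

\begin{proposition}\label{subdivision}
For every $\delta>0$ there is an admissible pattern all of whose embeddings $\phi$ satisfy $\diam\ell(\phi(V))<\delta$.
\end{proposition}

\begin{proof}
Fix a small $\theta>0$. Let $\mu_1\colon V\to V$ be the identity on $N_-$, and let it map the bar affinely onto $[0,\frac12-\theta]\times D$. Let $\mu_2$ be the identity on $N_+$, and let it map the bar affinely onto $[\frac12+\theta,1]\times D$. Place $\mu_1(N_+)$ and $\mu_2(N_-)$ as a Hopf pair in the remaining part of the bar. Up to isotopy, this is the gluing of two copies of $V$.

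Since $\beta$ is Brunnian, the map $\mu_{1*}a$ extends over $D^{4u}$ by homeomorphisms supported in $\ell^{-1}[0,\frac12+\theta]$. Likewise $\mu_{2*}a$ extends with support in $\ell^{-1}[\frac12-\theta,1]$. These extensions give chains $e_i\in C_{4u}(G)$ with $\partial e_i=\mu_ib$.

Compressing twists into the two short bars gives homomorphisms $\rho_1,\rho_2\colon\Gamma\to\Gamma$ with $\mu_i\gamma=\rho_i(\gamma)\mu_i$. They have commuting images and are homotopic to the identity. Moreover, $\rho_1(\Gamma)$ fixes $\mu_2$ and $e_2$, and $\rho_2(\Gamma)$ fixes $\mu_1$ and $e_1$.

\emph{Step 1: universal chains.} Let $R=C_*(\Gamma)$. Let $P$ be the differential graded $R$-module which is free on symbols $b_k,q_k$, with $\partial b_k=0$ and with $\partial q_k$ given by \eqref{tower}. The inclusion $Rb_0\to P$ is an $R$-linear homotopy equivalence, since each $q_k$ cancels $b_{k+1}$. Using $(\rho_1,\rho_2)\colon R\otimes R\to R$, form
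\[ T=R\otimes_{R\otimes R}(P\otimes P). \]
This module is free on the symbols $s\otimes t$, where $s,t$ are generators of $P$. Let $T_1$ and $T_2$ be the subcomplexes generated by the symbols $s\otimes b_0$ and $b_0\otimes t$ respectively, and put $\one=b_0\otimes b_0$. Each of $T$, $T_1$ and $T_2$ has homology $H_*(\Gamma)\one$, concentrated in even degrees.

Let $\xi_1,\xi_2\colon T\to T$ raise the index of the first and the second generator by one. These are commuting $R$-linear chain maps of degree $2u$, and $\xi_i$ preserves $T_i$. In $T_i$, the cycle $\xi_i\one$ is homologous to $\rho_i(\kappa)\one$, and hence to $\kappa\one$. So there are $v_i\in T_i$ with
\[ \partial v_i=(\kappa-\xi_i)\one. \]
Then $(\kappa-\xi_2)v_1-(\kappa-\xi_1)v_2$ is a cycle of odd degree, so there is $v_{12}\in T$ with
\[ \partial v_{12}=(\kappa-\xi_2)v_1-(\kappa-\xi_1)v_2. \]
Put $\sigma_k=\sum_{i+j=k-1}\xi_1^i\xi_2^j$, with $\sigma_0=0$. Since $\sigma_{k+1}=\xi_1\sigma_k+\xi_2^k=\xi_2\sigma_k+\xi_1^k$, we have
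\begin{equation}\label{telescope}
(\kappa\sigma_k-\sigma_{k+1})(v_2-v_1)=-\partial(\sigma_kv_{12})+\xi_1^kv_1-\xi_2^kv_2.
\end{equation}

\emph{Step 2: the new chains.} A tower in $S$ gives an $R$-linear chain map $P\to C_*(G)$. We obtain an $R$-linear chain map
\[ \Phi\colon T\to C_*(G),\qquad\Phi(s\otimes t)=\mu_1s\cdot\mu_2t. \]
Define $R$-linear maps $E_i\colon T_i\to C_*(G)$ of degree one by
\[ E_1(s\otimes b_0)=(-1)^{|s|}e_2\cdot\mu_1s,\qquad E_2(b_0\otimes t)=e_1\cdot\mu_2t. \]
Because $\rho_1(\Gamma)$ fixes $e_2$ and $\rho_2(\Gamma)$ fixes $e_1$, these formulas hold for all $s,t\in P$. The images of $\mu_{1*}$ and $\mu_{2*}$ commute, so $\partial E_i+E_i\partial=\Phi$ on $T_i$. Now put
\begin{align*}
b'_k&=\Phi(\sigma_k(v_2-v_1))-E_1(\xi_1^k\one)+E_2(\xi_2^k\one),\\
q'_k&=-\Phi(\sigma_kv_{12})+E_1(\xi_1^kv_1)-E_2(\xi_2^kv_2).
\end{align*}
We have
\[ \partial E_i(\xi_i^kv_i)=\Phi(\xi_i^kv_i)-\kappa E_i(\xi_i^k\one)+E_i(\xi_i^{k+1}\one). \]
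Together with \eqref{telescope}, this gives $\partial q'_k=\kappa b'_k-b'_{k+1}$. The cycle
\[ b'_0=e_2\cdot\mu_1b+e_1\cdot\mu_2b \]
does not depend on the tower. By Lemma \ref{gluing}(2) and Proposition \ref{beta}, it represents $\pm\beta*\beta=\pm4\beta_4=\pm2\kappa^2\beta$.

\emph{Step 3: supports.} The elements $\one,v_1,v_2,v_{12}$ involve finitely many coefficients from $R$, and the operators $\xi_i$ do not change coefficients. Let $\Gamma_0\subset\Gamma$ be a compact set carrying these coefficients. Let $K$ consist of the tuples
\[ (\gamma_*g;\ \gamma\mu_1,\gamma\mu_2), \]
where $\gamma\in\Gamma_0$, and $g$ is either $1$ or a point in the support of $e_1$ or $e_2$. Then $b'_k$ and $q'_k$ lie in $C_*(K(S))$ for all $k$. By Lemma \ref{normalize}, we may enlarge $K$ to an admissible pattern with the same embeddings.

Each of these embeddings satisfies $\diam\ell(\phi(X))\leq\frac12\diam\ell(X)+2\theta$ for all $X\subset V$. Hence the embeddings of the $j$-fold composite of $K$ satisfy $\diam\ell(\phi(V))\leq2^{-j}+4\theta$. This is less than $\delta$ for small $\theta$ and large $j$.
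\end{proof}

\subsection{Wrapping}

Subdivision does not shrink the two outer handles. We deal with them by replacing $V$ with a thin barbell whose bar runs around both. Call an embedding $V\to V$ \emph{$\varepsilon$-thin} if it maps every fiber of $\ell$ to a set of diameter less than $\varepsilon$. Let $\Lev$ be the monoid of embeddings $V\to V$ which map every fiber of $\ell$ into a fiber of $\ell$. It contains $\Gamma$ and the families $L_\pm$.

\begin{lemma}\label{omega}
There is a class $\omega\in H_{6u}(\Lev)$ with the following properties.
\begin{enumerate}[(1)]
\item For every $\varepsilon>0$, it is represented by a cycle of $\varepsilon$-thin embeddings.
\item $\kappa\omega=\omega\kappa$ in $H_*(\Lev)$.
\item $\omega\beta=\pm\kappa^3\beta$ in $H_*(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the target, let $x$ be the handle $N_-$ with the first half of its stem removed, and let $y=N_+$. Embed the left and right handles of the source as a Hopf pair $c,c'$ in the removed half of the stem. Let the bar of the source leave $c$, make a U-turn through $x$, run along the bar of the target, make a U-turn through $y$, and return along the bar to $c'$. Keep each disc $\{t\}\times D$ inside a fiber of $\ell$. Varying both U-turns by $\lambda$ gives a family $\Lambda\colon S^u\times S^u\to\Lev$. We put
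\[ \omega=\Lambda L_-L_+. \]

(1) The family $\Lambda$ factors through a fixed embedding $V\to S^1\times D$, which sends the handles into $J\times D$ for an arc $J$, and the bar onto the complementary tube. Shrinking $J$ and $D$ deforms $\Lambda$, inside $\Lev$, to an $\varepsilon$-thin family. Precomposition with elements of $\Lev$ preserves thinness.

(2) Stretch the left stem of the source over the first U-turn. This deformation stays in $\Lev$, because that U-turn lies in $N_-$. It rewrites the class of $\Lambda$ as $\iota\circ\ad(x,c)$. Here $\ad(x,c)$ is applied to the left handle, and $\iota$ is an $S^u$-family of embeddings
\[ V_2\cup([0,1]\times D)\cup N_+\to V \]
which carry $V_2$ into $N_-$ and are the identity on $x$. For every rooted embedding $f\colon N\to V_2$, the composites $\iota\circ f$ lie in $\Lev$. Twists of the bar can be slid into the left stem inside $\Lev$, both in the source and in the target. Proposition \ref{relations}(2) therefore gives
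\[ \kappa\omega=\iota\circ\kappa_x\circ A(x,c)\circ L_+=\iota\circ A(x,c)\circ\kappa\circ L_+=\omega\kappa. \]
In this formula we orient both left stems as the bar, so that no sign appears.

(3) In the space of all embeddings we may also stretch the right stem over the second U-turn. By Proposition \ref{relations}(1),
\[ \omega=\pm\cl\big(A(x,c),A(y,c')\big)=\pm\cl\big(A(c,x),A(c',y)\big), \]
where the two entries are applied to the two handles of $V$. The family $\cl(\ad(c,x),\ad(c',y))$ leaves the handles in place, while the tube joining them makes a U-turn through each member of a Hopf pair. By Construction \ref{kappa}, its class is $\pm\kappa$. So $\omega\beta=\pm\kappa L_-L_+\beta$, which is $\pm\kappa^3\beta$ by Proposition \ref{beta}.
\end{proof}

A chain realizing the relation in (2) need not be thin. We correct this by wrapping twice.

\begin{proposition}\label{wrapping}
For every $\varepsilon>0$ there is an admissible pattern all of whose embeddings are $\varepsilon$-thin.
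\end{proposition}

\begin{proof}
Choose an $\varepsilon$-thin cycle $w_1$ representing $\omega$, and a chain $z_1\in C_*(\Lev)$ with $\partial z_1=\kappa w_1-w_1\kappa$. The support of $z_1$ is compact. So there is $\varepsilon'>0$ such that its elements map sets of diameter less than $\varepsilon'$ to sets of diameter less than $\varepsilon$. Choose an $\varepsilon'$-thin cycle $w_2$ representing $\omega$, and $z_2\in C_*(\Lev)$ with $\partial z_2=\kappa w_2-w_2\kappa$. Put
\[ w=w_1w_2,\qquad z=z_1w_2+w_1z_2. \]
Then $\partial z=\kappa w-w\kappa$. The chains $w_1w_2$ and $w_1z_2$ are $\varepsilon$-thin because $w_2$ and $z_2$ lie in $\Lev$. The chain $z_1w_2$ is $\varepsilon$-thin by the choice of $\varepsilon'$.

Let $K$ consist of the pairs $(1;\phi)$ with $\phi$ in the support of $w$ or $z$. Given a tower in $S$, the chains
\[ b'_k=wb_k,\qquad q'_k=zb_k+wq_k \]
lie in $C_*(K(S))$ and satisfy \eqref{tower}. The cycle $b'_0=wb$ represents $\omega^2\beta=\pm\kappa^6\beta$. Now apply Lemma \ref{normalize}.
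\end{proof}

\begin{corollary}\label{mesh}
There are admissible patterns of arbitrarily small source mesh, and admissible patterns of arbitrarily small target mesh.
\end{corollary}

\begin{proof}
Let $K$ be as in Proposition \ref{wrapping}. By compactness, there is $\delta>0$ such that $\diam\phi(X)<\varepsilon$ for every embedding $\phi$ of $K$ and every compact $X\subset V$ with $\diam\ell(X)<\delta$. Let $K'$ be given by Proposition \ref{subdivision} for this $\delta$. Then $K\circ K'$ has source mesh less than $\varepsilon$, and its mirror has target mesh less than $\varepsilon$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{compact}]
The source mesh of a composite $K\circ K'$ is computed from the sets $\phi_i(\phi_{ij}(V))$, and its target mesh from the sets $g\phi_i(g_i\phi_{ij}(V))$. For fixed $K$, the maps $\phi_i$ and $g\phi_i$ form equicontinuous families. Hence either mesh of $K\circ K'$ is as small as we like once the corresponding mesh of $K'$ is small enough. By Corollary \ref{mesh}, we can choose admissible patterns $K_1,K_2,\dots$ inductively so that
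\[ K_{\leq j}=K_1\circ\dots\circ K_j \]
has source mesh less than $1/j$ for odd $j$, and target mesh less than $1/j$ for even $j$.

The sets $K_{\leq j}(G)$ decrease with $j$, and each contains a tower. For every $k\geq2$, we can therefore choose a cycle in $K_{\leq k}(G)$ representing $\beta_k$. Let $Z_0$ be the union of the supports of these cycles. For every $j$, the set $Z_0$ is contained in the union of $K_{\leq j}(G)$ and a compact set.

Let $d$ be the uniform metric on $G$, and consider an element $h=g\prod_i\phi_{i*}(h_i)$ of $K_{\leq j}(G)$. The product moves points only within the sets $\phi_i(V)$. So $d(h,g)$ is at most the target mesh, and $d(h^{-1},g^{-1})$ is at most the source mesh. Here $g$ ranges over a compact set. Taking $j$ even shows that $Z_0$ is totally bounded for $d$, and taking $j$ odd shows the same for $Z_0^{-1}$.

Thus $Z_0$ is totally bounded for the metric $d(h,h')+d(h^{-1},h'^{-1})$, which is complete and induces the topology of $G$. Its closure $Z$ is compact. The image of $H_*(Z)$ contains $\beta_k$ for all $k\geq2$, and these classes are nonzero by Proposition \ref{beta}(3).
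\end{proof}

\begin{proof}[Proof of Corollary \ref{shape}]
A map from $G$ to a CW complex $Y$ carries $Z$ into a finite subcomplex. By Theorem \ref{compact}, it cannot be injective on homology. This proves the first assertion.

The shape of a paracompact space computes homotopy classes of maps into CW complexes \cite[Theorem 7.1.0.1]{Lur}. If the shape of $G$ were constant, there would thus be a map $G\to Y$ to a CW complex inducing an isomorphism on rational sheaf cohomology. Since $G$ is metrizable and locally contractible \cite{Cer,EK}, its sheaf cohomology agrees with its singular cohomology. The map would then be an isomorphism on homology, which we have just excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every ANR has the homotopy type of a CW complex, so $G$ is not an ANR by Corollary \ref{shape}. The theorem now follows from Proposition \ref{change} below.
\end{proof}

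\appendix

\section{Changing the manifold}

It is a standard consequence of the work of Edwards and Kirby that the homeomorphism group problem is local in the manifold. We include a proof of the implication we need. Their deformation theorem \cite[Theorem 5.1]{EK} has the following two consequences.
\begin{enumerate}[(a)]
\item Let $V'$ be $V$ with an external collar. There are coordinate balls $B_1,\dots,B_r\subset\operatorname{int}V'$, an open neighborhood $U$ of $1$ in $\Homeo_\partial(V)$, and continuous maps $U\to\Homeo_\partial(B_i)$, $h\mapsto h_i$, which preserve $1$ and satisfy $h=h_1\cdots h_r$.
\item Let $B\subset\operatorname{int}B'$ be concentric coordinate balls in the interior of a manifold $M$. There are an open neighborhood $O$ of $1$ in $\Homeo(M)$ and a continuous map $O\to\Homeo_\partial(B')$ which leaves unchanged every element supported in $B$.
\end{enumerate}
The first is the fragmentation in the proof of \cite[Corollary 1.3]{EK}. For the second, apply the deformation theorem in a neighborhood of $\partial B'$ disjoint from $B$, and then restrict to $B'$.

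We also use two theorems of Hanner \cite{Han} about a separable metrizable space $X$. If $X$ is locally an ANR, then it is an ANR. The same conclusion holds if, for every open cover of $X$, the identity is homotopic to a map factoring through an ANR by a homotopy each of whose tracks lies in a member of the cover.

\begin{proposition}\label{change}
If $\Homeo(M)$ or $\Homeo_\partial(M)$ is an ANR for some nonempty $n$-manifold $M$, then $\Homeo_\partial(V)$ is an ANR.
\end{proposition}

\begin{proof}
Enlarge each $B_i$ in (a) to a ball $B'_i\subset\operatorname{int}V'$, and identify $B'_i$ with a coordinate ball in $M$. Let $O_i$ be the corresponding neighborhood from (b), taken in whichever of the two groups is assumed to be an ANR. After shrinking $U$, the inclusion of $U$ into $\Homeo_\partial(V')$ factors as
\[ U\xrightarrow{\ \chi\ }Y=O_1\times\dots\times O_r\xrightarrow{\ \psi\ }\Homeo_\partial(V'), \]
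and $Y$ is an ANR.

Choose a continuous family of homeomorphisms $f_t\colon V'\to V$, for $0<t\leq1$, such that $f_t|_V$ tends to the identity as $t\to0$. Then $(h,t)\mapsto(f_t|_V)_*h$ extends to a homotopy $U\times[0,1]\to\Homeo_\partial(V)$ starting at the inclusion. Given an open cover of $U$, a partition of unity provides a continuous function $t\colon U\to(0,1]$ such that the track of each $h$ up to time $t(h)$ lies in one member of the cover. The end of this shortened homotopy factors, by $h\mapsto(\chi(h),t(h))$, through
\[ \{(y,t)\in Y\times(0,1]\mid f_{t*}\psi(y)\in U\}. \]
This set is open in an ANR, and hence is an ANR. So $U$ is an ANR. Its translates cover $\Homeo_\partial(V)$, which is therefore an ANR as well.
\end{proof}

\begin{thebibliography}{Cau05}
\small

\bibitem[Bin52]{Bin} R.~H. Bing. A homeomorphism between the 3-sphere and the sum of two solid horned spheres. \emph{Ann. of Math.} 56, 1952.

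\bibitem[Bor48]{Bor} K. Borsuk. Sur un espace compact localement contractile qui n'est pas un r\'etracte absolu de voisinage. \emph{Fund. Math.} 35, 1948.

\bibitem[BW23]{BW} B. Botvinnik and T. Watanabe. Families of diffeomorphisms and concordances detected by trivalent graphs. \emph{J. Topol.} 16, 2023. arXiv:2201.11373.

\bibitem[Bud08]{Bud} R. Budney. A family of embedding spaces. \emph{Geom. Topol. Monogr.} 13, 2008.

\bibitem[BG19]{BG} R. Budney and D. Gabai. Knotted 3-balls in $S^4$. arXiv:1912.09029.

\bibitem[BL74]{BL} D. Burghelea and R. Lashof. The homotopy type of the space of diffeomorphisms I. \emph{Trans. Amer. Math. Soc.} 196, 1974.

\bibitem[Cau94]{Cau1} R. Cauty. Un espace m\'etrique lin\'eaire qui n'est pas un r\'etracte absolu. \emph{Fund. Math.} 146, 1994.

\bibitem[Cau05]{Cau2} R. Cauty. R\'etractes absolus de voisinage alg\'ebriques. \emph{Serdica Math. J.} 31, 2005.

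\bibitem[Cer69]{Cer} A.~V. \v{C}ernavski\u{\i}. Local contractibility of the group of homeomorphisms of a manifold. \emph{Mat. Sb.} 79, 1969.

\bibitem[CD77]{CD} D.~S. Coram and P.~F. Duvall. Approximate fibrations. \emph{Rocky Mountain J. Math.} 7, 1977.

\bibitem[EK71]{EK} R.~D. Edwards and R.~C. Kirby. Deformations of spaces of imbeddings. \emph{Ann. of Math.} 93, 1971.

\bibitem[Fer77]{Fer} S. Ferry. The homeomorphism group of a compact Hilbert cube manifold is an ANR. \emph{Ann. of Math.} 106, 1977.

\bibitem[Fre82]{Fre} M.~H. Freedman. The topology of four-dimensional manifolds. \emph{J. Differential Geom.} 17, 1982.

\bibitem[Geo72]{Geo} R. Geoghegan. On spaces of homeomorphisms, embeddings, and functions I. \emph{Topology} 11, 1972.

\bibitem[GK15]{GK} T.~G. Goodwillie and J.~R. Klein. Multiple disjunction for spaces of smooth embeddings. \emph{J. Topol.} 8, 2015. arXiv:1407.6787.

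\bibitem[Gou99]{Gou} M. Goussarov. Finite type invariants and $n$-equivalence of 3-manifolds. \emph{C. R. Acad. Sci. Paris} 329, 1999.

\bibitem[Hab00]{Hab} K. Habiro. Claspers and finite type invariants of links. \emph{Geom. Topol.} 4, 2000.

\bibitem[Han51]{Han} O. Hanner. Some theorems on absolute neighborhood retracts. \emph{Ark. Mat.} 1, 1951.

\bibitem[Hav73]{Hav} W.~E. Haver. Locally contractible spaces that are absolute neighborhood retracts. \emph{Proc. Amer. Math. Soc.} 40, 1973.

\bibitem[KS77]{KS} R.~C. Kirby and L.~C. Siebenmann. \emph{Foundational essays on topological manifolds, smoothings, and triangulations}. Ann. of Math. Studies 88, 1977.

\bibitem[KV25]{KV} C. Kremer and M. Volpe. Approximate fibrations in higher topos theory. arXiv preprint, 2025.

\bibitem[Lac69]{Lac} R.~C. Lacher. Cell-like mappings I. \emph{Pacific J. Math.} 30, 1969.

\bibitem[LM72]{LM} R. Luke and W.~K. Mason. The space of homeomorphisms on a compact two-manifold is an absolute neighborhood retract. \emph{Trans. Amer. Math. Soc.} 164, 1972.

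\bibitem[Lur09]{Lur} J. Lurie. \emph{Higher topos theory}. Ann. of Math. Studies 170, 2009.

\bibitem[Tor74]{Tor1} H. Toru\'nczyk. Absolute retracts as factors of normed linear spaces. \emph{Fund. Math.} 86, 1974.

\bibitem[Tor77]{Tor2} H. Toru\'nczyk. Homeomorphism groups of compact Hilbert cube manifolds which are manifolds. \emph{Bull. Acad. Polon. Sci.} 25, 1977.

\bibitem[Vog11]{Vog} P. Vogel. Algebraic structures on modules of diagrams. \emph{J. Pure Appl. Algebra} 215, 2011.

\bibitem[Wat09]{Wat} T. Watanabe. On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: Higher classes. \emph{J. Topol.} 2, 2009. Corrigendum, \emph{J. Topol.} 15, 2022.

\bibitem[Wes90]{Wes} J.~E. West. Open problems in infinite dimensional topology. In \emph{Open problems in topology}, North-Holland, 1990.

\end{thebibliography}
\end{document}
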